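\documentclass[12pt]{amsart}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremx}{Theorem}
\newtheorem*{corollaryx}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definitionx}{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title[The Centre of the Hofstadter Butterfly]{The Density of States at the Centre of the Hofstadter Butterfly}
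\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size of the density of states of the critical almost Mathieu operator near zero energy, for every irrational flux, in terms of the continued fraction of the flux. This settles, at the centre of the spectrum, the non-power-law scaling predicted by Yeo and Crowley. The mass of $[-\eps,\eps]$ is $\eps^{(1+o(1))/(\gamma\log|\log\eps|)}$, where $\gamma=16G/\pi^3$ and $G$ is Catalan's constant. The law holds in measure with respect to the flux. For almost every individual flux it is the sharp lower envelope, but not an asymptotic formula. In particular, for almost every flux the integrated density of states is not H\"older continuous. Averaged over the flux, the mass is asymptotic to $8G^2/(21\zeta(3)\log^2\eps)$.
\end{abstract}

\maketitle

{\tiny
\setcounter{tocdepth}{1}
\tableofcontents
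}

\section{Introduction}

In \cite{YC}, Yeo and Crowley proposed a scaling law for Harper's operator
\[ (H_{\alpha,\theta}u)(n)=u(n+1)+u(n-1)+2\cos 2\pi(\theta+n\alpha)\,u(n), \qquad u\in\ell^2(\ZZ), \]
also known as the critical almost Mathieu operator. For special values of the flux $\alpha$, such as the golden mean, the spectrum is observed to obey power laws whose exponents depend on $\alpha$, see \cite{KK}. A semiclassical renormalization argument led Yeo and Crowley to predict something else for almost every $\alpha$: an inverse energy $t$ and the corresponding length $r$ should be related by
\begin{equation}\label{eq:YC}
t\sim r^{\gamma\log\log r},
\end{equation}
with $\gamma$ independent of $\alpha$. In this paper, we decide in which sense \eqref{eq:YC} is true at zero energy, that is, at half filling. The length attached to an energy $\eps=1/t$ is the number of sites per state in $[-\eps,\eps]$, so we study the following quantity.

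\begin{definition}
Let $\mu_\alpha$ be the density of states measure, i.e., the spectral measure of $H_{\alpha,\theta}$ at $\delta_0$ averaged over $\theta\in\RR/\ZZ$. The \emph{central mass} is
\[ \nu_\alpha(\eps)=\mu_\alpha([-\eps,\eps]). \]
\end{definition}

\begin{example}\label{ex:intro}
The central mass is sensitive to parity. Consider
\[ \alpha=[0;2,2,2,4,2,6,2,8,\ldots], \qquad \alpha'=[0;1,2,2,2,4,2,6,2,8,\ldots]. \]
These numbers are Diophantine and have the same tail. Their convergents have denominators
\[ 1,2,5,12,53,118,\ldots \qquad\text{and}\qquad 1,1,3,7,17,75,\ldots \]
We will see in Example \ref{ex:parity} that $\nu_{\alpha'}(\eps)$ is bounded by a positive power of $\eps$, whereas
\[ \log\nu_\alpha(e^{-T})\sim-\tfrac14\sqrt{\pi T/G}\,\log T . \]
Here $G=\sum_{l\geq0}(-1)^l(2l+1)^{-2}=0.9159\ldots$ is Catalan's constant.
\end{example}

Our first goal is a formula for the central mass that is valid for every irrational flux. Our second is to evaluate it for a typical flux and on average. In the statements below, $\alpha=[0;a_1,a_2,\ldots]$ is irrational with convergents $p_j/q_j$. Further conventions are collected in Section \ref{sec:notation}.

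\subsection{The central mass at a fixed flux}

\begin{definitionx}[Definition \ref{def:action}]
The \emph{action up to length $N$} is
\[ \Lambda_\alpha(N)=\frac{4G}{\pi}\sum_{\substack{q_j\text{ even}\\ q_{j+1}\leq N}}a_{j+1}. \]
\end{definitionx}

\begin{theoremx}[Theorem \ref{thm:scales}]
There is an absolute constant $C$ such that, for every irrational $\alpha$ and every integer $N\geq2$,
\[ \nu_\alpha\big(N^{-C}e^{-\Lambda_\alpha(N)}\big)\leq\frac CN, \qquad \nu_\alpha\big(N^{C}e^{-\Lambda_\alpha(N)}\big)\geq\frac1{CN}. \]
\end{theoremx}

\begin{corollaryx}[Corollary \ref{cor:holder}]
The integrated density of states is H\"older continuous at the point $0$ if and only if $\Lambda_\alpha(N)=O(\log N)$.
\end{corollaryx}

A large partial quotient produces exponentially narrow Landau levels, whose widths are governed by a tunnelling action. This picture was developed by Wilkinson \cite{Wil} and made rigorous by Helffer and Sj\"ostrand \cite{HS}. Their analysis is not confined to the centre of the spectrum, but to iterate it they need the partial quotients to be large at every step, which holds only for a null set of $\alpha$. Bourgain \cite[Chapter 8]{Bou} observed that H\"older continuity fails for some Diophantine numbers of this kind. Krasovsky \cite{Kra} studied the gaps next to zero for well approximable $\alpha$ satisfying a parity condition. For arbitrary $\alpha$ one has the bound $\nu_\alpha(\eps)=O(1/|\log\eps|)$ of Craig and Simon \cite{CS}.

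Our proof does not approximate $H_{\alpha,\theta}$ by periodic operators. We use the chiral gauge, see \cite{WZ,BJK}, in which the zero mode is an alternating product of sines. Small eigenvalues are then counted by the large oscillations of this product, a principle established for random chains by Kotowski and Vir\'ag \cite{KV}. The main step is Proposition \ref{prop:profile}, which computes the logarithm of the product on $N$ sites with an error $O(\log N)$ that is uniform in $\alpha$. For products of sines without alternation, related expansions in the partial quotients are due to Bettin--Drappeau \cite{BD} and Aistleitner--Borda \cite{AB}.

\subsection{The scaling law for a typical flux}

Define an exponent $\rho_\alpha(\eps)$ by
\begin{equation}\label{eq:rho}
\nu_\alpha(\eps)=\eps^{\rho_\alpha(\eps)/\log|\log\eps|}.
\end{equation}
With $t=1/\eps$ and $r=1/\nu_\alpha(\eps)$, the relation $\log t\sim\gamma\log r\log\log r$ says that $\rho_\alpha(\eps)\to1/\gamma$.

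\begin{theoremx}[Theorem \ref{thm:typical}]
Let $\gamma=16G/\pi^3=0.4726\ldots$. As $\eps\to0$, the function $\alpha\mapsto\rho_\alpha(\eps)$ converges to $1/\gamma$ in Lebesgue measure. For almost every $\alpha$,
\[ \limsup_{\eps\to0}\rho_\alpha(\eps)=\frac1\gamma, \qquad \liminf_{\eps\to0}\rho_\alpha(\eps)=0. \]
In particular, for almost every $\alpha$ the integrated density of states is not H\"older continuous with any exponent.
\end{theoremx}

\begin{remark}
The form of the law, and its explanation by rare large partial quotients, come from \cite{YC}. The prediction there also covers the edge of the spectrum. Our method is specific to zero energy, and we prove nothing about the edge.
\end{remark}

\subsection{The average over the flux}

The measure $\int_0^1\mu_\alpha\,d\alpha$ is the spectral measure of the standard Cayley graph of the discrete Heisenberg group \cite{BVZ}. Near zero it is dominated by atypical fluxes.

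\begin{theoremx}[Theorem \ref{thm:average}]
As $\eps\to0$,
\[ \int_0^1\nu_\alpha(\eps)\,d\alpha\sim\frac{8G^2}{21\,\zeta(3)}\cdot\frac1{\log^2\eps}. \]
\end{theoremx}

A singularity of this shape was found by Dyson \cite{Dys} for a random chain, and in \cite{KV} for general random chains and for some groups of exponential growth. There the constant is a variance. Here it is a sum over the rational fluxes with even denominator.

\subsection{Notation}\label{sec:notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\ZZ$. The oscillation of a real function is its maximum minus its minimum. The letter $C$ denotes positive absolute constants that may change from line to line. In Sections \ref{S:chiral} and \ref{S:mode}, constants implied by $O(\cdot)$ are absolute as well. We put
\[ \kappa=\frac{4G}\pi, \qquad \theta_j=q_j\alpha-p_j, \qquad \lambda_j=\frac1{q_j|\theta_j|}, \]
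where $p_0=0$ and $q_0=1$. We use the standard facts
\[ \frac1{2q_{j+1}}<|\theta_j|<\frac1{q_{j+1}}, \qquad a_{j+1}<\lambda_j<a_{j+1}+2, \qquad q_{j+2}\geq2q_j, \]
as well as $a_1+\cdots+a_j\leq q_j$ and $\|n\alpha\|>1/(2q_j)$ for $0<|n|<q_j$.

\section{The chiral form and its small singular values}\label{S:chiral}

In this section, we replace Harper's operator by a first order difference operator with the same distribution of singular values. We then restrict it to a finite box and count the small singular values in terms of the zero mode.

\subsection{The chiral form}

For $x\in\RR/\ZZ$ put $c_i=c_i(x)=|2\sin\pi(x+i\alpha)|$, and define $F_x$ on $\ell^2(\ZZ)$ by
\begin{equation}\label{eq:F}
(F_xu)_i=c_{2i}u_i+c_{2i+1}u_{i+1}.
\end{equation}
The following is a version of the chiral gauge \cite{WZ,BJK}.

\begin{lemma}\label{lem:chiral}
The image of $\mu_\alpha$ under $E\mapsto E^2$ is the spectral measure of $F_x^*F_x$ at $\delta_0$, averaged over $x$.
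\end{lemma}

\begin{proof}
Write $H_{\alpha,\theta}=H=U+U^{-1}+V+V^{-1}$, where $U$ is the shift and $V$ is multiplication by $e(\theta+n\alpha)$. Then $UV=e(\alpha)VU$, and the moments of $\mu_\alpha$ are the constant terms of the powers of $H$. Put $X=UV^{-1}$ and $Y=UV$. We have $XY=e(\alpha)U^2=e(2\alpha)YX$. Hence $H^2=F^*F$ for
\[ F=UH=(1+X)+(1+e(-\alpha)X)Y. \]
The monomial $X^aY^b$ is a multiple of $U^{a+b}V^{b-a}$, so constant terms can be computed in the variables $X,Y$.

Now represent $X$ by multiplication with $-e(-x-2i\alpha)$ at the site $i$, and $Y$ by the shift. The constant term becomes the average over $x$ of the matrix element at $\delta_0$. The two coefficients of $F$ in row $i$ have moduli $c_{2i}$ and $c_{2i+1}$. We can remove their phases by multiplying with diagonal unitaries on both sides, which does not change the spectral measure of $F^*F$ at $\delta_0$.
\end{proof}

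\subsection{Finite boxes}

Let $F_{x,n}\colon\CC^{n+1}\to\CC^n$ be given by \eqref{eq:F} for $0\leq i<n$. Let $\cN_{x,n}(\eps)$ be the number of eigenvalues of $F_{x,n}^*F_{x,n}$ in $[0,\eps^2]$. Note that $1\leq\cN_{x,n}(\eps)\leq n+1$.

\begin{lemma}\label{lem:box}
For all $n\geq1$ and $\eps>0$,
\[ \int_0^1\frac{\cN_{x,n}(\eps)-1}{n+1}\,dx\leq\nu_\alpha(\eps)\leq\int_0^1\frac{\cN_{x,n}(\eps)}{n+1}\,dx. \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chiral} and a comparison of moments, the averaged eigenvalue distribution of a long box converges weakly to the image of $\mu_\alpha$. Take a box with $L(n+1)$ columns. Deleting $L-1$ rows splits it into $L$ boxes with $n+1$ columns, at translated values of $x$. This subtracts from $F^*F$ a non-negative matrix of rank at most $L-1$, so it raises the eigenvalue count by a number between $0$ and $L-1$. Integrate over $x$ and let $L\to\infty$. We get the claim at the continuity points of $\nu_\alpha$, hence everywhere by right continuity.
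\end{proof}

\subsection{Counting peaks}

If no $c_i$ vanishes, the kernel of $F_{x,n}$ is spanned by the \emph{zero mode} $((-1)^ie^{S_i})_{0\leq i\leq n}$, where
\begin{equation}\label{eq:S}
S_i=S_i(x)=\sum_{l=0}^{2i-1}(-1)^lf(x+l\alpha), \qquad f(x)=\log|2\sin\pi x|.
\end{equation}

\begin{definition}
Let $T>0$. Two indices $i<i'$ are \emph{$T$-separated} if $S_m\leq\min(S_i,S_{i'})-T$ for some $i<m<i'$. The \emph{number of peaks} $P_{x,n}(T)$ is the largest $r$ for which there are indices $0\leq i_1<\cdots<i_r\leq n$ such that consecutive ones are $T$-separated.
\end{definition}

The next lemma is a variant of the crossing count of \cite{KV}. We give a variational proof.

\begin{lemma}\label{lem:count}
Suppose that $c_i\geq b>0$ for $0\leq i<2n$.
\begin{enumerate}
\item If $\eps\geq4e^{-T}$, then $\cN_{x,n}(\eps)\geq P_{x,n}(T)$.
\item If $\eps<be^{-T}/(n+1)$, then $\cN_{x,n}(\eps)\leq P_{x,n}(T)$.
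\end{enumerate}
\end{lemma}

\begin{proof}
Write $F=F_{x,n}$ and $u_i=(-1)^ie^{S_i}z_i$. Then $|(Fu)_i|=c_{2i}e^{S_i}|z_i-z_{i+1}|$.

(1) Let $r=P_{x,n}(T)$, and let $i_1<m_1<i_2<\cdots<i_r$ be the peaks and the indices separating them. Cut the box after each $m_l$, and let $z$ take a constant value $\xi_l$ on the piece containing $i_l$. As $c_i\leq2$,
\[ \|Fu\|^2\leq8\sum_{l<r}e^{2S_{m_l}}\big(|\xi_l|^2+|\xi_{l+1}|^2\big)\leq16e^{-2T}\sum_{l\leq r}e^{2S_{i_l}}|\xi_l|^2\leq16e^{-2T}\|u\|^2. \]
These vectors $u$ form a space of dimension $r$, so the min-max principle applies.

(2) Order the indices by the value of $S$, breaking ties arbitrarily. Let $I(i)$ be the largest interval of indices containing $i$ on which $S>S_i-T$, and let $i^*$ be its highest element. Since $I(i^*)\subset I(i)$, we have $i^{**}=i^*$. Let $Z$ be the set of all $i^*$. Given two elements of $Z$, with $i$ the lower one, the other lies outside $I(i)$. So they are $T$-separated, and $|Z|\leq P_{x,n}(T)$.

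Suppose that $u$ vanishes on $Z$. Summing the differences of $z$ from $i$ to $i^*$ gives
\[ |u_i|=e^{S_i}|z_i-z_{i^*}|\leq b^{-1}e^T\sum_l|(Fu)_l|. \]
Hence $\|u\|\leq(n+1)b^{-1}e^T\|Fu\|$ on a subspace of codimension $|Z|$, and we conclude by min-max.
\end{proof}

We call a sequence \emph{unimodal} if it is first non-decreasing and then non-increasing. Monotone sequences are included.

\begin{lemma}\label{lem:unimodal}
Suppose that $S_i=A_i+B_i$ for $0\leq i\leq n$, that the oscillation of $B$ is less than $T$, and that $\{0,\ldots,n\}$ is a union of $r$ intervals on which $A$ is unimodal. Then $P_{x,n}(T)\leq r$.
\end{lemma}

\begin{proof}
If $i<m<i'$ lie in one interval, then $A_m\geq\min(A_i,A_{i'})$, so $S_m>\min(S_i,S_{i'})-T$. Thus each interval contains at most one peak.
\end{proof}

\section{The profile of the zero mode}\label{S:mode}

In this section, we evaluate the sums \eqref{eq:S}. Define $(Dh)(x)=h(x)+h(x+\alpha)$. Then
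\begin{equation}\label{eq:telescope}
\sum_{l=0}^{2n-1}(-1)^l(Dh)(x+l\alpha)=h(x)-h(x+2n\alpha),
\end{equation}
so we want to solve $Dh=f$ approximately. We cut $f$ into one piece for each convergent. Within a piece, only the odd multiples of $q_j/2$ turn out to matter.

\subsection{Cutting into scales}

The Fourier coefficients of $f$ are $\hat f(0)=0$ and $\hat f(m)=-1/(2|m|)$ for $m\neq0$. Fix a smooth even function $0\leq\chi\leq1$ that equals $1$ on $[-\frac18,\frac18]$ and vanishes outside $(-\frac14,\frac14)$. For a function $u$ on the circle and $M\geq1$, put
\[ u^{[M]}(x)=\sum_m\chi(m/M)\hat u(m)e(mx). \]
Note that $f^{[1]}=0$.

\begin{lemma}\label{lem:piece}
For $1\leq q\leq M$, the function $g=f^{[M]}-f^{[q]}$ satisfies
\[ |g(x)|\leq C\min\Big(1+\log\frac Mq,\ \frac1{q^2\|x\|^2}\Big). \]
\end{lemma}

\begin{proof}
The first bound follows by summing $1/|m|$ over $q/8\leq|m|\leq M/4$. For the second, let $\phi(t)=-(1-\chi(t))/(2|t|)$. This function is smooth and $\phi''$ is integrable. We have $\hat g(m)=\phi(m/q)/q-\phi(m/M)/M$. So the second differences of $\hat g$ have $\ell^1$-norm at most $Cq^{-2}$, which gives $|1-e(x)|^2|g(x)|\leq Cq^{-2}$.
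\end{proof}

\begin{definition}\label{def:split}
Let $q=q_j\leq M\leq q_{j+1}$ and $g=f^{[M]}-f^{[q]}$. If $q$ is even, the \emph{resonant part} $g^\sharp$ is the part of the Fourier series of $g$ supported on the odd multiples of $q/2$. If $q$ is odd, we put $g^\sharp=0$. The \emph{non-resonant part} is $g^\flat=g-g^\sharp$.
\end{definition}

Since $\chi(l/2)=0$ for odd $l$, for even $q$ we have
\begin{equation}\label{eq:sharp}
g^\sharp(x)=-\sum_{l\text{ odd}}\chi\Big(\frac{lq}{2M}\Big)\frac{e(lqx/2)}{q|l|}, \qquad \sum_m|\widehat{g^\sharp}(m)|\leq\frac Cq\Big(1+\log\frac Mq\Big).
\end{equation}

\subsection{The non-resonant part}

Estimating the small divisors $1+e(m\alpha)$ one at a time would lose a factor $\log q$, which is too much for Theorem \ref{thm:typical}. We instead write the solution as a weighted sum along the orbit, and use that $g$ is concentrated near $0$.

\begin{lemma}\label{lem:flat}
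There is a trigonometric polynomial $h$ with $Dh=g^\flat$ and $|h|\leq C(1+\log(M/q))$.
\end{lemma}

\begin{proof}
Let $m$ be a frequency of $g^\flat$. Then $mp_j/q-\frac12$ is not an integer. For odd $q$ this is clear. For even $q$ it holds because $p_j$ is odd and prime to $q$, while $m\not\equiv q/2$ modulo $q$. Hence $\|mp_j/q-\frac12\|\geq1/(2q)$. As $|m|\leq q_{j+1}/4$, we also have $|m\alpha-mp_j/q|\leq1/(4q)$. Therefore
\begin{equation}\label{eq:divisor}
\|m\alpha-\tfrac12\|\geq\frac1{4q}.
\end{equation}

Consider the smooth function on the circle
\[ K(t)=\frac{1-\chi(q\|t-\frac12\|)}{1+e(t)}. \]
It vanishes for $\|t-\frac12\|\leq1/(8q)$ and satisfies $|K''(t)|\leq C\|t-\frac12\|^{-3}$. So $|\hat K(n)|\leq Cq^2/n^2$. Multiplying $K$ by $1+e(t)$ shows that $\hat K(n)+\hat K(n-1)=\delta_{n,0}+O(1/q)$. Starting from $n=q$, we conclude that $\hat K(n)=O(1)$ for $|n|\leq q$. Altogether,
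\begin{equation}\label{eq:K}
|\hat K(n)|\leq C(1+|n|/q)^{-2}.
\end{equation}

Put $h(x)=\sum_n\hat K(n)g^\flat(x+n\alpha)$. Then $\hat h(m)=K(m\alpha)\widehat{g^\flat}(m)$, and \eqref{eq:divisor} gives $Dh=g^\flat$. For $q$ consecutive values of $n$, the points $x+n\alpha$ have mutual distances greater than $1/(2q)$. By Lemma \ref{lem:piece} and \eqref{eq:sharp}, the sum of $|g^\flat|$ over these points is at most $C(1+\log(M/q))$. Summing over blocks of length $q$ with the weights \eqref{eq:K} proves the bound.
\end{proof}

\subsection{The resonant part}

\begin{definition}
Define
\[ w(y)=\frac2\pi\sum_{\substack{l>0\\ l\text{ odd}}}\frac{\sin2\pi ly}{l^2}, \qquad\text{and}\qquad v_j(x)=\frac1{q_j\theta_j}\,w\Big(\frac{q_jx}2\Big) \quad\text{for even }q_j. \]
\end{definition}

We have $w'(y)=-2\log|\tan\pi y|$. So $w$ increases on $[-\frac14,\frac14]$ and decreases on $[\frac14,\frac34]$, and its extreme values are $w(\pm\frac14)=\pm\kappa/2$. It is bounded, and smooth near $\pm\frac14$, so
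\begin{equation}\label{eq:quadratic}
|w(\pm\tfrac14+t)\mp\kappa/2|\leq Ct^2.
\end{equation}
The function $v_j$ has period $2/q_j$ and oscillation $\kappa\lambda_j$. Along the orbit it varies slowly:
\begin{equation}\label{eq:slow}
v_j(x+2n\alpha)=\frac1{q_j\theta_j}\,w\Big(\frac{q_jx}2+n\theta_j\Big).
\end{equation}

\begin{lemma}\label{lem:sharp}
Let $q=q_j$ be even and $q\leq M\leq q_{j+1}$.
\begin{enumerate}
\item There is $h$ with $Dh=g^\sharp$ and $|h-v_j^{[M]}|\leq C(1+\log(M/q))$.
\item If $M=q_{j+1}$, then $|v_j-v_j^{[M]}|\leq C$.
\item The $L^2$-norm of $D(v_j-v_j^{[M]})$ is at most $CM^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=lq/2$ with $l$ odd. Since $p_j$ is odd,
\[ 1+e(m\alpha)=1-e(l\theta_j/2), \qquad \hat v_j(m)=\frac1{\pi iq\theta_j\,l|l|}. \]
If $|m|\leq M/4$, then $|l\theta_j|\leq\frac14$, so
\[ \frac1{1+e(m\alpha)}=-\frac1{\pi il\theta_j}+O(1). \]
Dividing the coefficients in \eqref{eq:sharp} by $1+e(m\alpha)$ gives (1). In (2), the difference is at most
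\[ C\lambda_j\sum_{|l|>q_{j+1}/(4q)}l^{-2}\leq C\lambda_j\,\frac q{q_{j+1}}\leq C. \]
Finally, $|1+e(m\alpha)|\leq\pi|l\theta_j|$ for all odd $l$. So the Fourier coefficients of the function in (3) are at most $1/(2|m|)$ in modulus, and they vanish for $|m|\leq M/8$.
\end{proof}

\subsection{The profile}

\begin{proposition}\label{prop:profile}
For an integer $N\geq2$ put
\[ W_N=\sum_{\substack{q_j\textup{ even}\\ q_j<N}}v_j. \]
There is a set $\Omega_N\subset\RR/\ZZ$ of measure at least $1-C/N$ such that, for $x\in\Omega_N$, we have $c_i(x)\geq N^{-2}$ for $0\leq i<6N$, and
\[ S_n(x)=W_N(x)-W_N(x+2n\alpha)+O(\log N) \qquad\text{for }0\leq n\leq3N. \]
\end{proposition}

\begin{proof}
The condition on the $c_i$ excludes a set of measure at most $C/N$. Choose $k$ with $q_k\leq N^4<q_{k+1}$. For $j\leq k$ put $M_j=\min(q_{j+1},N^4)$ and $g_j=f^{[M_j]}-f^{[q_j]}$. Then
\[ f^{[N^4]}=\sum_{j\leq k}g_j, \qquad \sum_{j\leq k}\Big(1+\log\frac{M_j}{q_j}\Big)\leq C\log N. \]
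Apply Lemma \ref{lem:flat} and Lemma \ref{lem:sharp}\,(1) to every $g_j$. Then replace $v_j^{[M_j]}$ by $v_j$, using Lemma \ref{lem:sharp}\,(2) for $j<k$ and (3) for $j=k$. The function $f-f^{[N^4]}$ has $L^2$-norm at most $CN^{-2}$, so we obtain
\[ f=D\Big(h+\sum_{\substack{q_j\text{ even}\\ j\leq k}}v_j\Big)+r, \qquad |h|\leq C\log N, \qquad \|r\|_{L^2}\leq CN^{-2}. \]
By Markov's inequality, $\sum_{l<6N}|r(x+l\alpha)|\leq1$ outside a set of measure $C/N$. In view of \eqref{eq:telescope}, it remains to discard the terms with $N\leq q_j\leq N^4$.

For all $y\notin\frac12\ZZ$ and all $t$ we have
\[ |w(y+t)-w(y)|\leq C|t|\Big(1+\log\frac1{\|2y\|}\Big). \]
Indeed, for $|t|\leq\|2y\|/4$ this follows from the formula for $w'$. For larger $|t|$ it holds because the mean of $|w'|$ on any interval of length $|t|$ is at most $C(1+\log^+(1/|t|))$.

Now require $\|q_jx\|\geq N^{-2}$ for all $j\leq k$. This excludes a set of measure at most $CN^{-2}\log N$. By \eqref{eq:slow},
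\[ \sum_{\substack{q_j\text{ even}\\ N\leq q_j\leq N^4}}|v_j(x+2n\alpha)-v_j(x)|\leq C\log N\sum_{q_j\geq N}\frac n{q_j}\leq C\log N. \qedhere \]
\end{proof}

\section{The even convergents determine the central mass}\label{S:scales}

We now insert the profile into the peak count. The point of the lower bound is that the functions $v_j$ can be made nearly extremal simultaneously, so that their oscillations add up.

\begin{definition}\label{def:action}
The \emph{action up to length $N$} is
\[ \Lambda_\alpha(N)=\kappa\sum_{\substack{q_j\text{ even}\\ q_{j+1}\leq N}}a_{j+1}. \]
\end{definition}

Note that $\Lambda_\alpha(N)\leq\kappa N$, and that the sum has at most $C\log N$ terms.

\begin{theorem}\label{thm:scales}
There is an absolute constant $C$ such that, for every irrational $\alpha$ and every integer $N\geq2$,
\[ \nu_\alpha\big(N^{-C}e^{-\Lambda_\alpha(N)}\big)\leq\frac CN, \qquad \nu_\alpha\big(N^{C}e^{-\Lambda_\alpha(N)}\big)\geq\frac1{CN}. \]
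\end{theorem}

\begin{proof}
Write $\Lambda=\Lambda_\alpha(N)$. We start with the upper bound. The terms of $W_N$ with $q_{j+1}\leq N$ have total oscillation at most $\Lambda+C\log N$. There is at most one other term. It has $N<q_{j+1}$, hence $N|\theta_j|<1$. By \eqref{eq:slow}, we can split $\{0,\ldots,N\}$ into three intervals on which $n\mapsto v_j(x+2n\alpha)$ is monotone.

Proposition \ref{prop:profile} and Lemma \ref{lem:unimodal} now give $P_{x,N}(\Lambda+C\log N)\leq3$ for $x\in\Omega_N$. By Lemma \ref{lem:count}\,(2), we get $\cN_{x,N}(N^{-C}e^{-\Lambda})\leq3$ on $\Omega_N$, with a larger $C$. The complement of $\Omega_N$ has measure at most $C/N$, so Lemma \ref{lem:box} yields the upper bound.

For the lower bound, let $q_k\leq N<q_{k+1}$. Then $\Lambda=\Lambda_\alpha(q_k)\leq\kappa q_k$. Since $\nu_\alpha(4)=1$, there is nothing to prove if $q_k$ is bounded by an absolute constant. As the claim for $q_k$ implies the one for $N$, we may assume that $N=q_k$ and that $\Omega_N$ has measure at least $\frac12$.

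Run through the indices $j<k$ with $q_j$ even in increasing order. At each step choose a maximum point $x_j$ of $v_j$ within $1/q_j$ of the point chosen before. The last point $x^+$ satisfies
\[ \|x^+-x_j\|\leq\sum_{i>j}\frac1{q_i}\leq\frac C{q_{j+1}}. \]
If $\|z-x^+\|\leq3/q_k$, then \eqref{eq:quadratic} gives
\[ v_j(z)\geq\frac{\kappa\lambda_j}2-C\lambda_j\Big(\frac{q_j}{q_{j+1}}\Big)^2\geq\frac{\kappa a_{j+1}}2-C \]
for each of these $j$. So $W_N(z)\geq\Lambda/2-C\log N$. As $W_N$ is odd, we have $W_N(z)\leq-\Lambda/2+C\log N$ for $\|z+x^+\|\leq3/q_k$.

Comparing $\alpha$ with $p_k/q_k$ shows that any $q_k$ consecutive points of the sequence $x+2n\alpha$ come within $3/q_k$ of every point of the circle. So there are $n_1<n_2<n_3$ in $\{0,\ldots,3N\}$ at which this sequence is within $3/q_k$ of $-x^+$, $x^+$ and $-x^+$, respectively. Put $T=\Lambda-C\log N$ with $C$ large. We may assume $T>0$, again because $\nu_\alpha(4)=1$. For $x\in\Omega_N$, Proposition \ref{prop:profile} shows that $n_1$ and $n_3$ are $T$-separated. Hence $\cN_{x,3N}(4e^{-T})\geq2$ on $\Omega_N$ by Lemma \ref{lem:count}\,(1), and Lemma \ref{lem:box} gives
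\[ \nu_\alpha(4e^{-T})\geq\frac1{2(3N+1)}. \qedhere \]
\end{proof}

\begin{corollary}\label{cor:holder}
We have $\nu_\alpha(\eps)=O(\eps^s)$ for some $s>0$ if and only if $\Lambda_\alpha(N)=O(\log N)$.
\end{corollary}

\begin{proof}
If $\Lambda_\alpha(N)\leq A\log N$, then $\nu_\alpha(N^{-C-A})\leq C/N$ for all $N\geq2$. Conversely, a H\"older bound and the second inequality of Theorem \ref{thm:scales} give $e^{s\Lambda_\alpha(N)}=O(N^{1+Cs})$.
\end{proof}

\begin{example}\label{ex:parity}
We return to Example \ref{ex:intro}. For $\alpha'$ all denominators are odd, so the action vanishes and Corollary \ref{cor:holder} applies. For $\alpha$ we have $a_{2n-1}=2$ and $a_{2n}=2n$, and $q_j$ is even exactly when $j$ is odd. Thus
\[ \Lambda_\alpha(q_{2n})=\kappa n(n+1), \qquad \log q_{2n}\sim n\log n. \]
Apply Theorem \ref{thm:scales} with $N=q_{2n}$ and $n\sim(1\pm\eta)\sqrt{T/\kappa}$, and let $\eta\to0$. This gives $\log\nu_\alpha(e^{-T})\sim-\frac12\sqrt{T/\kappa}\,\log T$, as stated there.
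\end{example}

\section{Typical and averaged flux}\label{S:metric}

In this section, $\alpha$ is uniformly distributed in $(0,1)$ and $T=|\log\eps|$. For a typical flux, the action reaches the value $T$ through about $T/\log T$ convergents. The average is dominated by the fluxes for which one convergent suffices.

\subsection{The scaling law}

Recall the exponent $\rho_\alpha$ from \eqref{eq:rho}. With $L=-\log\nu_\alpha(\eps)$, it equals $L\log T/T$.

\begin{theorem}\label{thm:typical}
Let $\gamma=16G/\pi^3$. As $\eps\to0$, we have $\rho_\alpha(\eps)\to1/\gamma$ in measure. For almost every $\alpha$,
\[ \limsup_{\eps\to0}\rho_\alpha(\eps)=\frac1\gamma, \qquad \liminf_{\eps\to0}\rho_\alpha(\eps)=0, \]
and the integrated density of states is not H\"older continuous with any exponent.
\end{theorem}

\begin{proof}
Put $\Lambda_k=\Lambda_\alpha(q_k)$ and
\[ \beta=\frac{\pi^2}{12\log2}, \qquad \sigma=\frac\kappa{3\log2}, \qquad\text{so that}\qquad \frac\sigma\beta=\frac{4\kappa}{\pi^2}=\gamma. \]
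By L\'evy's theorem \cite{Lev}, $\log q_k\sim\beta k$ for almost every $\alpha$. By Proposition \ref{prop:metric}, the ratio $\Lambda_k/(k\log k)$ tends to $\sigma$ in measure, and almost everywhere its lower limit is at least $\sigma$ and its upper limit is infinite. Theorem \ref{thm:scales} says that
\begin{align}
T\leq\Lambda_k-C\log q_k\quad&\Longrightarrow\quad L\leq\log q_k+\log C,\label{eq:imp1}\\
T\geq\Lambda_k+C\log q_k\quad&\Longrightarrow\quad L\geq\log q_k-\log C.\label{eq:imp2}
\end{align}

Fix $0<\eta<1$ and let $k_\pm=\lfloor(1\pm\eta)T/(\sigma\log T)\rfloor$, so that $\sigma k_\pm\log k_\pm\sim(1\pm\eta)T$. For almost every $\alpha$, the hypothesis of \eqref{eq:imp1} holds with $k=k_+$ for all large $T$. Hence $\limsup\rho_\alpha\leq(1+\eta)/\gamma$. The hypothesis of \eqref{eq:imp2} holds with $k=k_-$ on a set whose measure tends to $1$. Hence $\rho_\alpha(\eps)\geq(1-2\eta)/\gamma$ on a set whose measure tends to $1$. This proves convergence in measure. It follows that $\rho_\alpha\to1/\gamma$ almost everywhere along some sequence of $\eps$, so the upper limit equals $1/\gamma$. Its finiteness rules out a H\"older bound at $0$.

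For almost every $\alpha$ there is a sequence of $k$ along which $\Lambda_k/(k\log k)\to\infty$. Take $T=\Lambda_k-C\log q_k$ along this sequence. Then $T/(k\log T)\to\infty$, while $L=O(k)$ by \eqref{eq:imp1}. So the lower limit is $0$.
\end{proof}

\subsection{The average}

\begin{theorem}\label{thm:average}
We have
\[ \lim_{\eps\to0}\ \log^2\eps\int_0^1\nu_\alpha(\eps)\,d\alpha=\frac{8G^2}{21\,\zeta(3)}. \]
\end{theorem}

\begin{proof}
Fix $0<\eta<\frac14$, let $T$ be large and put $N=\lceil T^3\rceil$. Among the indices $j$ that occur in $W_N$, choose one with the largest $\lambda_j$. Call it the \emph{leading index}, and write $p/q$, $\theta$ and $\lambda$ for its data. If $W_N$ has no terms, put $\lambda=0$. Call $\alpha$ \emph{good} if the sum of $\kappa\lambda_j$ over the other indices in $W_N$ is at most $\eta T$, and \emph{bad} otherwise.

We first dispose of the bad set. All indices in $W_N$ are at most $C\log T$. If $\alpha$ is bad, two of them have $a_{j+1}\geq\eta T/(C\log T)$. By \eqref{eq:conditional}, the bad set has measure $O_\eta(T^{-2}\log^4T)$. Theorem \ref{thm:scales} at length $\lfloor T/2\rfloor$, where the action is at most $\kappa T/2<0.6\,T$, gives $\nu_\alpha(\eps)\leq C/T$ uniformly in $\alpha$. So the bad set contributes $o(T^{-2})$ to the integral.

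Now let $\alpha$ be good and $x\in\Omega_N$. By Proposition \ref{prop:profile} and \eqref{eq:slow}, for $0\leq n\leq N$ we have
\[ S_n=A_n+B_n, \qquad A_n=\pm\lambda\,w\Big(\frac{qx}2+n\theta\Big), \]
where $B$ has oscillation at most $\frac32\eta T$. By Lemma \ref{lem:count},
\[ P_{x,N}(T+2)\leq\cN_{x,N}(\eps)\leq P_{x,N}(T-4\log N). \]
We make three observations.
\begin{enumerate}
\item If $\kappa\lambda\leq(1-2\eta)T$, the oscillation of $S$ is less than $T-4\log N$. So $\cN_{x,N}(\eps)=1$.
\item Cutting at the minima of $\pm w$ splits the box into at most $N|\theta|+2$ intervals on which $A$ is unimodal. So $\cN_{x,N}(\eps)\leq N|\theta|+2$ by Lemma \ref{lem:unimodal}.
\item Suppose $\kappa\lambda\geq(1+2\eta)T$. The argument of $w$ passes at least $N|\theta|-1$ maxima of $\pm w$, with a minimum between consecutive ones. It moves in steps of size $|\theta|\leq1/\lambda$. By \eqref{eq:quadratic}, the sequence $A$ comes within $C$ of the extreme value each time. So $\cN_{x,N}(\eps)\geq N|\theta|-1$.
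\end{enumerate}

Write $\delta=\alpha-p/q$, so that $|\theta|=q|\delta|$ and $\lambda=1/(q^2|\delta|)$. Put $\delta_\pm=\kappa/((1\pm2\eta)q^2T)$. By Lemma \ref{lem:box}, a good $\alpha$ satisfies
\begin{equation}\label{eq:plateau}
q|\delta|\,\mathbf 1_{|\delta|\leq\delta_+}-\frac CN\leq\nu_\alpha(\eps)\leq q|\delta|\,\mathbf 1_{|\delta|\leq\delta_-}+\frac CN,
\end{equation}
where the terms with $\delta$ are absent if $W_N$ has no terms. Note that
\[ \int_{|\delta|\leq\delta_\pm}q|\delta|\,d\delta=\frac{\kappa^2}{(1\pm2\eta)^2q^3T^2}. \]
For an upper bound on the integral, we sum this over all reduced fractions $p/q\in(0,1)$ with $q$ even.

For a lower bound, fix $Q$ and keep the fractions with $q\leq Q$. For large $T$ the intervals $|\alpha-p/q|\leq\delta_+$ are disjoint. On such an interval $p/q$ is a convergent of $\alpha$, by Legendre's criterion. If $\alpha$ is good, this convergent must belong to the leading index, so \eqref{eq:plateau} applies. Removing the bad set costs $o(T^{-2})$, since $q\delta_+\leq C/T$.

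Letting $T\to\infty$, and then $Q\to\infty$ and $\eta\to0$, we find that the limit exists and equals $\kappa^2\sum_{q\text{ even}}\varphi(q)q^{-3}$, where $\varphi$ is Euler's function. The sum over all $q$ is $\zeta(2)/\zeta(3)$, and its Euler factor at $2$ is $7/6$. So the even $q$ contribute one seventh of it, and the limit is
\[ \frac{16G^2}{\pi^2}\cdot\frac{\pi^2}{42\,\zeta(3)}=\frac{8G^2}{21\,\zeta(3)}. \qedhere \]
\end{proof}

\appendix

\section{Metric results on continued fractions}

We need a version with a parity condition of Khintchine's weak law for sums of partial quotients \cite{Khi}. Let $\PP$ be Lebesgue measure on $(0,1)$, let $\cF_j$ be generated by $a_1,\ldots,a_j$, and put $y_j=q_{j-1}/q_j\in[0,1]$. Given $\cF_j$, the tail $s=[0;a_{j+1},a_{j+2},\ldots]$ has density $(1+y_j)/(1+y_js)^2$. Hence, for integers $t\geq1$,
\begin{equation}\label{eq:conditional}
\frac1t\leq\PP(a_{j+1}\geq t\mid\cF_j)=\frac{1+y_j}{t+y_j}\leq\frac2t.
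\end{equation}
Let $e_j=1$ if $q_j$ is even and $e_j=0$ otherwise. This variable is $\cF_j$-measurable, and $e_0=0$.

\begin{lemma}\label{lem:parity}
For almost every $\alpha$ we have $\sum_{j<k}e_j(1+y_j)\sim k/(3\log2)$.
\end{lemma}

\begin{proof}
Jager and Liardet \cite{JL} proved that the map
\[ (s,g)\mapsto\left(\{1/s\},\ g\begin{pmatrix}0&1\\1&\lfloor1/s\rfloor\end{pmatrix}\right) \]
of $(0,1)\times GL_2(\ZZ/2\ZZ)$ is ergodic for the product of the Gauss measure and the uniform measure. Starting from $(\alpha,1)$, the lower right entry of the matrix after $j$ steps is $q_j$ modulo $2$. This entry vanishes for two of the six matrices. So for almost every $\alpha$ and every integer $t\geq1$, the indices with $e_j=1$ and $a_{j+1}\geq t$ have density $\frac13\log_2(1+1/t)$. By \eqref{eq:conditional} and the strong law for bounded martingale differences,
\[ \frac1k\sum_{j<k}e_j\,\frac{1+y_j}{t+y_j}\longrightarrow\frac13\log_2\Big(1+\frac1t\Big) \]
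almost everywhere. Multiply by $t$ and let $t\to\infty$.
\end{proof}

\begin{proposition}\label{prop:metric}
Let $Z_k=\sum_{j<k}e_ja_{j+1}$. Then $Z_k/(k\log k)\to1/(3\log2)$ in measure. For almost every $\alpha$,
\[ \liminf_{k\to\infty}\frac{Z_k}{k\log k}\geq\frac1{3\log2}, \qquad \limsup_{k\to\infty}\frac{Z_k}{k\log k}=\infty. \]
\end{proposition}

\begin{proof}
For $j\geq1$ put $X_j=e_j\min(a_{j+1},j)$. By \eqref{eq:conditional},
\[ \EE(X_j\mid\cF_j)=e_j(1+y_j)\log j+O(1), \qquad \EE X_j^2\leq4j. \]
The series $\sum_{j\geq2}\EE X_j^2/(j\log j)^2$ converges. So the martingale convergence theorem and Kronecker's lemma give $\sum_{j<k}(X_j-\EE(X_j\mid\cF_j))=o(k\log k)$ almost everywhere. With Lemma \ref{lem:parity} we obtain
\[ \sum_{j<k}X_j\sim\frac{k\log k}{3\log2} \]
almost everywhere. As $Z_k\geq\sum_{j<k}X_j$, the bound on the lower limit follows.

Let $R=\lceil k\log^2k\rceil$. Outside a set of measure $O(\log^{-2}k)$, we have $a_{j+1}\leq R$ for all $j<k$. In that case
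\[ 0\leq Z_k-\sum_{j<k}X_j\leq\sum_{1\leq j<k}\big(\min(a_{j+1},R)-j\big)^+. \]
The right hand side has mean at most $2\sum_{1\leq j<k}\log(R/j)=O(k\log\log k)$. This proves convergence in measure.

Finally, for large $j$ let $t_j=\lceil j\log j\log\log j\rceil$. By Lemma \ref{lem:parity}, the indices with $e_j=1$ have positive lower density almost everywhere, so $\sum e_j/t_j=\infty$ by partial summation. By \eqref{eq:conditional} and the conditional Borel--Cantelli lemma, $e_ja_{j+1}\geq t_j$ holds infinitely often. So the upper limit is infinite.
\end{proof}

\end{document}
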